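\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{ozawa}{Ozawa's Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathfrak A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\boldsymbol d}
\newcommand{\Tensor}{\hat\otimes}
\newcommand{\lsum}[1]{\text{$\ell^{#1}$-}\bigoplus}
\title{$\B(\ell^p(E))$ is sometimes amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}
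\begin{document}
\maketitle

\begin{abstract}
Runde proved that $\B(\ell^p(E))$ is not amenable if $p\in(1,\infty)$ and $E$ is an $\mathcal L^p$-space. We extend this to all $p\in[1,\infty]$ and all non-zero $E$ with local unconditional structure. We then show that a hypothesis on $E$ is needed: there is a non-zero reflexive $E$ with $\B(\ell^p(E))$ amenable if and only if $p\in(1,\infty)$. In fact, for $p\in(1,\infty)\setminus\{2\}$, the space $\ell^p$ has an infinite-dimensional closed subspace $E\cong\ell^p(E)$ such that $\B(E)$ is amenable. This answers Runde's question of whether $\B(E)$ can be amenable for an infinite-dimensional reflexive $E$. Moreover, every Banach space is $1$-complemented in a space $E$ with $\B(E)$ amenable.
\end{abstract}

\section*{Introduction}
When B.~E.~Johnson introduced amenable Banach algebras, he asked whether the algebra $\B(E)$ of bounded operators on an infinite-dimensional Banach space $E$ could be one of them (\cite[10.4]{Joh1}). As H.~G.~Dales observed, the space of S.~A.~Argyros and R.~G.~Haydon (\cite{AH}) shows that it can: there, $\B(E)$ is the unitization of the amenable algebra $\K(E)$ of compact operators. That space and its relatives (see \cite{MPZ}, for instance) are $\mathcal L^\infty$-spaces designed to carry very few operators.

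For spaces with many operators, the results have been negative. The Hilbert space case belongs to $C^*$-algebra theory. C.~J.~Read proved that $\B(\ell^1)$ is not amenable (\cite{Rea}), and after work of G.~Pisier (\cite{Pis}), N.~Ozawa treated $\ell^1$, $\ell^2$, and $\ell^\infty$ together (\cite{Oza}). Building on \cite{Oza} and on joint work with M.~Daws (\cite{DR}), V.~Runde then showed that $\B(\ell^p(E))$ is not amenable whenever $p\in(1,\infty)$ and $E$ is an $\mathcal L^p$-space (\cite[Theorem 4.4]{Run}). Later, E.~Aldabbas dealt with all infinite-dimensional $\mathcal L^p$-spaces for $p\in[1,\infty)$ (\cite{Ald}), and Y.~Choi gave a short argument for $L^1[0,1]$ and some related spaces (\cite{Cho}). Two questions suggest themselves, the second of which is \cite[Question 2]{Sur}:
\begin{quote}
\textit{Does Runde's theorem hold for every Banach space $E\neq\{0\}$? Can $\B(E)$ be amenable if $E$ is reflexive and of infinite dimension?}
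\end{quote}

We first enlarge the scope of Runde's theorem. It holds for every $p\in[1,\infty]$ and every $E\neq\{0\}$ with local unconditional structure, and so for all non-zero Banach lattices (Corollary \ref{lustcor}). For $p=1,\infty$, it also holds for every $E\neq\{0\}$ that is complemented in its bidual (Corollary \ref{endcor}). The proof of the latter result uses neither expanders nor property $(T)$.

Our main result is that the two questions nevertheless have the answers ``no'' and ``yes'', respectively. For each $p\in(1,\infty)$, there is an $\ell^p$-sum $E\cong\ell^p(E)$ of finite-dimensional spaces such that $\B(E)$ is amenable, with the least possible constant $1$ (Theorem \ref{main}). One such space is W.~B.~Johnson's space $C_p$ from \cite{WBJ}. If $p\neq2$, another is a subspace of $\ell^p$, and hence uniformly convex. The same method shows that every Banach space is $1$-complemented in a space $E$ with $\B(E)$ amenable, so that every Banach algebra embeds into an amenable one.

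The idea is as follows. Given finitely many operators on an arbitrary Banach space $E$, we renorm a finite power of $E$ to get a space $G$ such that $\B(G,E)\Tensor\B(E,G)$ contains a tensor that behaves like an approximate diagonal for these operators. If $E$ is sufficiently universal, then it contains a well complemented copy of $G$, and the tensor can be moved into $\B(E)\Tensor\B(E)$.

The preprint \cite{DN} asserts that $\B(E)$ is not amenable if $E\cong E\oplus E$ is infinite-dimensional, reflexive, and has the approximation property. This conflicts with Theorem \ref{main}. The assertion is derived from a hereditary property of amenability that does not hold; we give a counterexample to that property after Corollary \ref{range}.

\section{Approximate diagonals}
All spaces are complex. We write $\otimes$ for the algebraic and $\Tensor$ for the projective tensor product, and $p'$ for the exponent conjugate to $p$. For a Banach algebra $\A$, the space $\A\Tensor\A$ is a bimodule via $x\cdot(a\otimes b)\cdot y=xa\otimes by$, and $\Delta(a\otimes b):=ab$. We take the characterization from \cite{Joh2} as our definition.

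\begin{definition}
A Banach algebra $\A$ is \emph{amenable} if it has an \emph{approximate diagonal}, that is, a bounded net $(\dd_\nu)$ in $\A\Tensor\A$ with $x\cdot\dd_\nu-\dd_\nu\cdot x\to0$ and $x\Delta\dd_\nu\to x$ for all $x\in\A$. It is \emph{$1$-amenable} if the net can be chosen in the closed unit ball.
\end{definition}

By density, an approximate diagonal can be chosen in $\A\otimes\A$. If $\A$ is unital, we can also arrange that $\Delta\dd_\nu=1$ by adding $(1-\Delta\dd_\nu)\otimes1$.

For Banach spaces $E$ and $G$, the same formulae make $\B(G,E)\Tensor\B(E,G)$ a $\B(E)$-bimodule with a map $\Delta$ into $\B(E)$. We say that $G$ \emph{factors through $E$ with constant $\lambda$} if there are $U\in\B(G,E)$ and $R\in\B(E,G)$ with $RU=\id_G$ and $\|R\|\|U\|\le\lambda$.

\begin{lemma}\label{crit}
Let $E$ be a Banach space. Suppose that, for any contractions $T_1,\dots,T_m\in\B(E)$ and any $\epsilon>0$, there are a Banach space $G$ that factors through $E$ with constant $1+\epsilon$ and $\dd\in\B(G,E)\Tensor\B(E,G)$ such that
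\begin{equation}\label{central}
\Delta\dd=\id_E,\qquad\|\dd\|\le1+\epsilon,\qquad\|T_j\cdot\dd-\dd\cdot T_j\|\le\epsilon\quad(j=1,\dots,m).
\end{equation}
Then $\B(E)$ is $1$-amenable.
\end{lemma}
\begin{proof}
With $U$ and $R$ as above, $a\otimes b\mapsto aR\otimes Ub$ is a bimodule map into $\B(E)\Tensor\B(E)$. It has norm at most $1+\epsilon$ and preserves $\Delta$. The images of the tensors $(1+\epsilon)^{-2}\dd$ form the required net.
\end{proof}

\section{Non-amenability and local unconditional structure}
We follow the strategy of \cite{Oza} and \cite{Run}, with Khintchine's inequality in place of the estimates for summing norms in \cite{Run}. Let $\|\cdot\|_1$ denote the trace norm of a matrix. The following is the lemma stated and proved under the same name in \cite[Section 2]{Run}, with tensors written as matrices and the quantifiers negated. (The $N_n$ are the cardinalities of the projective planes over the finite prime fields.)

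\begin{ozawa}
There are $m\in\N$, $\epsilon_0>0$, and, for each $n\in\N$, signed permutation matrices $w_{1,n},\dots,w_{m,n}$ of some size $N_n$ with the following property. For each $r\in\N$, there is $n\in\N$ such that every $N_n\times N_n$ matrix $S$ of rank at most $r$ satisfies
\[
\epsilon_0\|S\|_1\le\sum_{j=1}^m\|w_{j,n}S-Sw_{j,n}\|_1.
\]
\end{ozawa}

\begin{definition}[\cite{GL}]
A Banach space $E$ has \emph{local unconditional structure} (\emph{l.u.st.}) with constant $\Lambda$ if, for each finite-dimensional subspace $F$ of $E$, there are a finite-dimensional space $Y$ with a $1$-unconditional basis and operators $u\colon F\to Y$ and $v\colon Y\to E$ such that $vu$ is the inclusion map and $\|u\|\|v\|\le\Lambda$.
\end{definition}

All $\mathcal L^p$-spaces have l.u.st. So do all Banach lattices, with a universal constant, and their complemented subspaces (\cite[Chapter 17]{DJT}).

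We call $H=(\C^N,\|\cdot\|)$ \emph{symmetric} if the signed permutation matrices are isometries of $H$. For $x\in E$ and $x^*\in E^*$, we regard $x\otimes x^*$ as an operator on $E$.

\begin{lemma}\label{khin}
Let $E$ have l.u.st.\ with constant $\Lambda$, and let $F\subset E$ be a finite-dimensional subspace. Then there are finitely many $x_i\in E$ and $x_i^*\in E^*$ such that $\sum_ix_i\otimes x_i^*$ is the identity on $F$ and
\[
\sum_i\|a(x_i\otimes x_i^*)b\|_1\le3\Lambda N\|a\|\|b\|
\]
whenever $H$ is symmetric of dimension $N$, $a\in\B(E,H)$, and $b\in\B(H,F)$.
\end{lemma}
\begin{proof}
Choose $Y,u,v$ as in the definition, and let $(e_i)$ be the basis of $Y$. Put $x_i:=ve_i$, and let $x_i^*$ extend $u^*e_i^*$. The first claim is clear, and unconditionality gives
\begin{equation}\label{unc}
\sum_i|\langle y,x_i^*\rangle||\langle x_i,\phi\rangle|\le\Lambda\|y\|\|\phi\|\qquad(y\in F,\ \phi\in E^*).
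\end{equation}
Let $\sigma,\tau$ be independent and uniformly distributed on $\{-1,1\}^N$. By Khintchine's inequality,
\[
\|a(x_i\otimes x_i^*)b\|_1=\|ax_i\|_{\ell^2_N}\|b^*x_i^*\|_{\ell^2_N}\le3\,\mathbb E\,|\langle x_i,a^*\tau\rangle||\langle b\sigma,x_i^*\rangle|.
\]
In view of (\ref{unc}), it remains to see that $\|\sigma\|_H\|\tau\|_{H^*}\le N$. We may take $\sigma=\tau=(1,\dots,1)$. Averaging $\xi\in H$ over all permutations then gives $N^{-1}|\langle\xi,\tau\rangle|\|\sigma\|_H\le\|\xi\|_H$, as needed.
\end{proof}

\begin{theorem}\label{lust}
Let $E$ be a Banach space with l.u.st.
\begin{items}
\item If $E$ has an infinite-dimensional complemented subspace that has a symmetric basis or is isomorphic to $\ell^\infty$, then $\B(E)$ is not amenable.
\item If, for some $q\in[1,\infty]$, the spaces $\ell^q_N$ factor through $E$ with a constant independent of $N$, then $\ell^\infty(\K(E))$ is not amenable.
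\end{items}
\end{theorem}
\begin{proof}
Let $\A$ be the algebra in question. We claim that there are $t_1,\dots,t_m\in\A$, a constant $K$, and, for each $n$, a contractive homomorphism $\theta_n\colon\A\to\B(E)$, a symmetric space $H_n$ of dimension $N_n$, and operators $\iota_n\colon H_n\to E$ and $\rho_n\colon E\to H_n$ such that
\[
\rho_n\iota_n=\id,\quad\|\rho_n\|\|\iota_n\|\le K,\quad\rho_n\theta_n(t_j)=w_{j,n}\rho_n,\quad\theta_n(t_j)\iota_n=\iota_nw_{j,n}.
\]
In case (i), give the subspace an equivalent norm that is invariant under signed permutations, and split its coordinates into blocks $H_n$ of lengths $N_n$. Let $t_j$ act as $w_{j,n}$ on the $n$-th block and as zero on a complement of the subspace, and let $\theta_n$ be the identity. In case (ii), take $H_n=\ell^q_{N_n}$ and $t_j=(\iota_nw_{j,n}\rho_n)_n$, and let $\theta_n$ be the $n$-th coordinate map.

Suppose that $\A$ is amenable, and let $\epsilon>0$. There is $\dd=\sum_{k=1}^ra_k\otimes b_k$ with $\|t_1\Delta\dd-t_1\|<\epsilon$ for which we have finite representations
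\[
t_j\cdot\dd-\dd\cdot t_j=\sum_la_{j,l}\otimes b_{j,l},\qquad\sum_l\|a_{j,l}\|\|b_{j,l}\|<\epsilon\qquad(j=1,\dots,m).
\]
Choose $n$ for this $r$ by Ozawa's Lemma, and drop it from the notation. Apply Lemma \ref{khin} to the span $F$ of the ranges of all $\theta(b_k)\iota$ and $\theta(b_{j,l})\iota$, and put
\[
S_i:=\sum_{k=1}^r\rho\,\theta(a_k)(x_i\otimes x_i^*)\theta(b_k)\iota.
\]
Each $S_i$ has rank at most $r$, and
\[
w_jS_i-S_iw_j=\sum_l\rho\,\theta(a_{j,l})(x_i\otimes x_i^*)\theta(b_{j,l})\iota.
\]
Moreover, $w_1(\sum_iS_i-\id)=\rho\,\theta(t_1\Delta\dd-t_1)\iota$, so that $\|\sum_iS_i-\id\|_{\B(H)}\le K\epsilon$. The trace of $\sum_iS_i$ thus has modulus at least $(1-K\epsilon)N$. Hence
\[
\epsilon_0(1-K\epsilon)N\le\epsilon_0\sum_i\|S_i\|_1\le\sum_{j=1}^m\sum_i\|w_jS_i-S_iw_j\|_1\le3m\Lambda KN\epsilon,
\]
which is false for small $\epsilon$.
\end{proof}

\begin{corollary}\label{lustcor}
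Let $p\in[1,\infty]$, and let $E\neq\{0\}$ have l.u.st. Then $\B(\ell^p(E))$ is not amenable.
\end{corollary}
\begin{proof}
A finite-dimensional subspace of $\ell^p(E)$ lies in $\lsum{p}_nF_n$ for certain finite-dimensional $F_n\subset E$. Its inclusion map therefore factors, with constant $\Lambda$, through a Banach lattice $\lsum{p}_nY_n$. Thus $\ell^p(E)$ has l.u.st., and it contains $\ell^p$ as a complemented subspace.
\end{proof}

\begin{remark}
For $N=1$, the condition on the basis in \cite[Theorem 3.2]{Run} says that the basis is unconditional, so Theorem \ref{lust}(ii) contains that theorem. By a result of L.~Tzafriri (\cite{Tza}), the hypothesis of (ii) holds in every infinite-dimensional space with an unconditional basis; see \cite{JT} for the extension to l.u.st.
\end{remark}

\section{The non-amenability of $\B(\ell^1(E))$ and $\B(\ell^\infty(E))$}
At the endpoints, there is a second obstruction, which needs no unconditionality.

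\begin{lemma}\label{bidual}
Let $E$ be complemented in $E^{**}$, let $\B(E)$ be amenable, and let $X$ be isomorphic to a complemented subspace of $E$. Then there is $C>0$ such that, for each $P\in\B(X)$, there is a projection $\pi$ from $X^{**}$ onto $X$ with $\|\pi\|\le C$ and $\|P\pi-\pi P^{**}\|\le\frac14$.
\end{lemma}
\begin{proof}
Let $\pi_0\colon E^{**}\to E$ be a projection, and let $\iota\colon X\to E$ and $\rho\colon E\to X$ satisfy $\rho\iota=\id_X$. Define a bounded map $\Phi\colon\B(E)\Tensor\B(E)\to\B(X^{**},X)$ by $\Phi(a\otimes b):=\rho a\pi_0(b\iota)^{**}$. If $\Delta\dd=\id_E$, then $\Phi(\dd)$ is a projection onto $X$. With $T:=\iota P\rho$, we have $P\Phi(\dd)-\Phi(\dd)P^{**}=\Phi(T\cdot\dd-\dd\cdot T)$. Now let $\dd$ run through an approximate diagonal.
\end{proof}

Recall that a Banach space $Y$ is \emph{$\lambda$-injective} if operators into $Y$ extend to arbitrary superspaces with their norms increased by a factor of at most $\lambda$. Commutative von Neumann algebras are $1$-injective. In the next proof, the spaces $Z$ are those of W.~B.~Johnson and J.~Lindenstrauss (\cite{JL}), and the lower estimate for projections is of the kind found in \cite{Dit}.

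\begin{theorem}\label{end}
Let $E$ be complemented in $E^{**}$ and contain a complemented copy of $\ell^1$ or of $\ell^\infty$. Then $\B(E)$ is not amenable.
\end{theorem}
\begin{proof}
Suppose otherwise, let $C$ be as in Lemma \ref{bidual} for $X=\ell^1$ or $X=\ell^\infty$, and fix $k\in\N$.

\emph{The case $X=\ell^1$.} Let $Q\colon\ell^1\to L^1[0,1]$ be a metric surjection, and let $Z$ be $\ell^1$ with the equivalent norm $\|x\|/k+\|Qx\|$. The map $x\mapsto(x/k,Qx)$ identifies $Z$ with the kernel of the metric surjection
\[
\psi\colon\ell^1\oplus_1L^1\to L^1,\qquad(y,f)\mapsto Qy-f/k.
\]
As $L^\infty$ is $1$-injective, $\psi^*L^\infty$ is $1$-complemented in $\ell^\infty\oplus_\infty L^\infty$. The quotient map from $\ell^\infty\oplus_\infty L^\infty$ onto $Z^*$ therefore has a right inverse of norm at most $2$, so that $Z^*$ is $2$-injective.

Let $q\colon X\to Z$ be a metric surjection. The isometry $q^*$ has a left inverse of norm at most $2$. Its adjoint yields $s\colon Z\to X^{**}$ with $\|s\|\le2$ and $q^{**}s=\id_Z$. Since $Z$ is isomorphic to $\ell^1$, there is also $s_0\in\B(Z,X)$ with $qs_0=\id_Z$. Choose $\pi$ for $P:=s_0q$. As $qP=q$ and $P^{**}s=s_0$, we get
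\[
\|q\pi s-\id_Z\|=\|q(P\pi-\pi P^{**})s\|\le\tfrac12.
\]
Hence $\frac12\|z\|\le\|\pi sz\|\le2C\|z\|$ for $z\in Z$.

Lift the Rademacher functions through $Q$ to vectors $z_n$ of $\ell^1$-norm at most $2$. In $Z$, they are $1$-separated, and any signed sum of $2k$ distinct ones has norm at most $4+\sqrt{2k}$. After passing to a subsequence, the vectors $\pi s(z_{2n}-z_{2n-1})\in\ell^1$ tend to zero coordinatewise. They have norm at least $\frac12$, so some $k$ of them have a sum of norm at least $k/4$. Thus $k/4\le2C(4+\sqrt{2k})$, which fails for large $k$.

\emph{The case $X=\ell^\infty$.} Realize $X$ as $\ell^\infty(\mathcal T)$, where $\mathcal T$ is the tree of all sequences in $\N$ of length at most $k$. Let $\mathcal U_0$ and $\mathcal U_1$ be free ultrafilters containing the even and the odd numbers, respectively. For $f\in X$, put
\[
(Df)(t,i):=\lim_{n\to\mathcal U_i}f(t,n)-f(t)\qquad(t\text{ of length less than }k,\ i=0,1).
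\]
The operator $D$ has a bounded right inverse $g\mapsto f$, given by $f(\emptyset):=0$ and $f(t,n):=f(t)+g(t,n\bmod2)$. So $Y:=\ker D$ is the range of a bounded projection $P$; choose $\pi$ for this $P$. As $Y$ is a commutative $C^*$-algebra, $Y^{\perp\perp}\cong Y^{**}$ is $1$-injective. There is thus a contraction $s\colon X\to Y^{\perp\perp}$ that is the identity on $Y$. Since $P^{**}s=s$, the projection $\Pi:=P\pi s$ onto $Y$ has norm at most $C+\frac14$.

We finish by showing that $\|\Pi\|\ge k/3$. For $t\in\mathcal T$ and $A\subset\mathcal T$, put $\mu_t(A):=(\Pi1_A)(t)$. Each $\mu_t$ is finitely additive with variation at most $\|\Pi\|$. If $t$ has length less than $k$, then $\mu_t(A)=\lim_{n\to\mathcal U_i}\mu_{(t,n)}(A)$ for $i=0,1$. Let $[t]$ consist of $t$ and its extensions. Then $1_{[t]}\in Y$, so that $\mu_t([t])=1$.

Suppose that $t$ has length $l<k$ and that $A_1,\dots,A_l\subset\mathcal T\setminus[t]$ are disjoint with $|\mu_t(A_j)|>\frac13$. Partition $[t]$ into sets $B_0,B_1$ with $[(t,n)]\subset B_{n\bmod2}$ for all $n$, and choose $i$ with $|\mu_t(B_i)-1|\ge\frac12$. For a suitable $n$ of parity $i$, the node $t':=(t,n)$ satisfies $|\mu_{t'}(B_i)-1|>\frac13$ and $|\mu_{t'}(A_j)|>\frac13$ for $j\le l$. With $A_{l+1}:=B_i\setminus[t']$, we are in the same situation at level $l+1$. Starting at the root, we reach in $k$ steps a measure of variation at least $k/3$.
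\end{proof}

Theorem \ref{end} applies, for example, to all infinite-dimensional von Neumann algebras and their preduals. If $E$ is complemented in $E^{**}$, then $\ell^p(E)$ is complemented in the dual space $\ell^p(E^{**})$ and hence in its own bidual. This gives:

\begin{corollary}\label{endcor}
Let $E\neq\{0\}$ be complemented in $E^{**}$. Then neither $\B(\ell^1(E))$ nor $\B(\ell^\infty(E))$ is amenable.
\end{corollary}

\section{Almost central tensors}
We now construct tensors satisfying (\ref{central}) for an arbitrary Banach space $E$. A tensor will be shown to have small projective norm by expanding it in a well chosen basis. This device comes from the counterexamples to the approximation problem (\cite{Enf}, \cite{Dav}), and the mixture of $\ell^q$- and $\ell^2$-norms below is in the spirit of \cite{Sza}.

For a vector $u$ in a Hilbert space, we write $u^*$ for the linear functional $(\,\cdot\,|u)$.

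\begin{lemma}\label{bases}
Let $q\in[1,\infty)\setminus\{2\}$, $M\in\N$, and $\delta>0$. Then there are a finite-dimensional Hilbert space $V\neq\{0\}$, orthonormal bases $\mathcal O_0,\dots,\mathcal O_M$ of $V$, a number $s\in\N$, and linear maps $J_0,\dots,J_M\colon V\to\ell^q_s$ such that, for each $\alpha$ and each $u\in\mathcal O_\alpha$:
\begin{items}
\item $\|J_\alpha u\|\le1+\delta$, and $\|J_\beta u\|\le\delta$ for $\beta\neq\alpha$;
\item there is $\phi\in(\ell^q_s)^*$ with $\|\phi\|\le1$, $\phi J_\alpha=u^*$, and $\phi J_\beta=0$ for $\beta\neq\alpha$.
\end{items}
\end{lemma}
\begin{proof}
Choose $n$ so large that $\gamma:=n^{-|1/2-1/q|}$ satisfies $(1+\delta)\gamma\le\delta$. The space $\C^n$ has the standard orthonormal basis and the Fourier basis, whose entries all have modulus $n^{-1/2}$. If $q>2$, call these bases $(f_i)$ and $(g_i)$, respectively, and let $A\colon\C^n\to\ell^q_n$ be the identity. If $q<2$, interchange the names, and let $A$ be $n^{1/2-1/q}$ times the identity. In both cases,
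\[
\|Af_i\|=1,\qquad\|Ag_i\|=\gamma,\qquad|f_i^*(v)|\le\|Av\|\quad(v\in\C^n).
\]
By Dvoretzky's theorem, there are $k\in\N$ and $B\colon\C^n\to\ell^q_k$ with
\[
\|v\|_2\le\|Bv\|\le(1+\delta)^{1/M}\|v\|_2\qquad(v\in\C^n).
\]

Let $V$ be the Hilbert space tensor product of $M+1$ copies of $\C^n$, numbered $0,\dots,M$. Let $\mathcal O_\alpha$ be the product basis that uses $(f_i)$ in position $\alpha$ and $(g_i)$ elsewhere. Let $J_\alpha$ be the tensor product of $A$ in position $\alpha$ and $B$ elsewhere. It takes values in $\ell^q_{nk^M}$, and we place these $M+1$ target spaces on disjoint sets of coordinates of a single space $\ell^q_s$.

The $\ell^q$- and $\ell^{q'}$-norms are multiplicative on elementary tensors. For $u\in\mathcal O_\alpha$, the vector $J_\beta u$ has $M$ factors of norm at most $(1+\delta)^{1/M}$. Its remaining factor is some $Af_i$ if $\beta=\alpha$ and some $Ag_i$ otherwise. This proves (i). By the Hahn--Banach theorem, each $f_i^*$ is the composition of $A$ with a functional of norm at most one, and likewise for $g_i^*$ and $B$. The tensor product of these functionals, extended by zero, is as required in (ii).
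\end{proof}

Call a norm on $E^s=\ell^q_s\otimes E$ \emph{admissible} if $\|\xi\otimes x\|\le\|\xi\|\|x\|$ and $\|\phi\otimes\id_E\|\le\|\phi\|$ for all $\xi\in\ell^q_s$, $x\in E$, and $\phi\in(\ell^q_s)^*$. Such a norm induces the product topology.

\begin{proposition}\label{tensor}
Let $E$ be a Banach space, let $T_1,\dots,T_m\in\B(E)$ be contractions, let $q\in[1,\infty)\setminus\{2\}$, and let $\epsilon>0$. Then there are $r,s\in\N$ and a left invertible operator $\Theta\colon E^{2r}\to E^s$, with matrix entries in the linear span of $\id_E,T_1,\dots,T_m$, that has the following property. If $\ell^q_s\otimes E$ carries any admissible norm and $G$ is $E^{2r}$ with the norm $\|\Theta\,\cdot\,\|$, then some $\dd\in\B(G,E)\otimes\B(E,G)$ satisfies (\ref{central}).
\end{proposition}
\begin{proof}
Write operators $E^2\to E$ as rows, operators $E\to E^2$ as columns, and $1$ for $\id_E$. Put $a_0:=(1,0)$ and $b_0:=\binom10$. For $T\in\B(E)$, we have
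\begin{equation}\label{zero}
\begin{split}
Ta_0\otimes b_0-a_0\otimes b_0T={}&(T,1)\otimes\binom1{-T}+(1,1)\otimes\binom{-T}T\\
&+(T-1,0)\otimes\binom0T+(0,1)\otimes\binom{T-1}0.
\end{split}
\end{equation}
Indeed, of the four components of the right hand side in $\B(E)\otimes\B(E)$, the first is $T\otimes1-1\otimes T$, and the other three,
\[
-T\otimes T+1\otimes T+(T-1)\otimes T,\qquad1\otimes1-1\otimes T+1\otimes(T-1),\qquad-1\otimes T+1\otimes T,
\]
vanish. The point of (\ref{zero}) is that each of its four terms $a\otimes b$ satisfies $ab=0$. (It reflects the fact that matrix algebras are zero product determined; see \cite{BGS}.)

Let $M:=4m$, and denote the four terms for $T=T_j$ by $a_\alpha\otimes b_\alpha$ with $4j-3\le\alpha\le4j$. Then
\begin{equation}\label{prod}
a_0b_0=1,\qquad a_\alpha b_\alpha=0\quad(\alpha\ge1),\qquad\|a_\beta b_\alpha\|\le4\quad(0\le\alpha,\beta\le M).
\end{equation}
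Apply Lemma \ref{bases} with $\delta:=\epsilon/(16M)$, let $r:=\dim V$, and define
\[
\Theta:=\sum_{\beta=0}^MJ_\beta\otimes a_\beta\colon\ E^{2r}=V\otimes E^2\to\ell^q_s\otimes E.
\]
For $u\in\mathcal O_\alpha$ and $\phi$ as in Lemma \ref{bases}(ii), we have $(\phi\otimes1)\Theta=u^*\otimes a_\alpha$. Since $a_0$ and $a_4$ are the two coordinate maps of $E^2$, it follows that $\Theta$ is left invertible. It also follows that
\begin{equation}\label{aest}
\|u^*\otimes a_\alpha\|_{\B(G,E)}\le1\qquad(u\in\mathcal O_\alpha).
\end{equation}
Let $u\otimes b_\alpha$ denote the operator $x\mapsto u\otimes b_\alpha x$ from $E$ to $G$. As $\Theta(u\otimes b_\alpha x)=\sum_\beta J_\beta u\otimes a_\beta b_\alpha x$, Lemma \ref{bases}(i) and (\ref{prod}) give, for $u\in\mathcal O_\alpha$,
\begin{equation}\label{best}
\|u\otimes b_\alpha\|_{\B(E,G)}\le\begin{cases}1+\delta+4M\delta,&\alpha=0,\\4M\delta,&\alpha\ge1.\end{cases}
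\end{equation}

For an orthonormal basis $\mathcal O$ of $V$, define
\[
\Gamma\colon\B(E^2,E)\otimes\B(E,E^2)\to\B(G,E)\otimes\B(E,G),\quad a\otimes b\mapsto\frac1r\sum_{u\in\mathcal O}(u^*\otimes a)\otimes(u\otimes b).
\]
This is a $\B(E)$-bimodule map with $\Delta\Gamma(a\otimes b)=ab$. It does not depend on $\mathcal O$, because $\sum_{u\in\mathcal O}u^*\otimes u\in V^*\otimes V$ does not. Put $\dd:=\Gamma(a_0\otimes b_0)$, so that $\Delta\dd=\id_E$. Computing $\Gamma(a_\alpha\otimes b_\alpha)$ in the basis $\mathcal O_\alpha$ and using (\ref{aest}) and (\ref{best}), we obtain $\|\dd\|\le1+\delta+4M\delta\le1+\epsilon$ and
\[
\|T_j\cdot\dd-\dd\cdot T_j\|\le\sum_{\alpha=4j-3}^{4j}\|\Gamma(a_\alpha\otimes b_\alpha)\|\le16M\delta=\epsilon.\qedhere
\]
\end{proof}

\section{The amenability of $\B(\ell^p(E))$ for universal $E$}
The space $G$ in Proposition \ref{tensor} is isomorphic to $E^{2r}$, but with a constant that depends on $m$ and $\epsilon$. We need spaces $E$ through which all such $G$ factor uniformly.

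\begin{definition}\label{univ}
Let $p\in(1,\infty)$. A class $\mathcal C$ of finite-dimensional normed spaces is \emph{$p$-suitable} if it contains $\C$ and is closed under isometries, subspaces, finite $\ell^p$-sums, and finite $\ell^q$-sums for some $q\in[1,\infty)\setminus\{2\}$. Given such a class, choose a countable subfamily that is dense in it for the Banach--Mazur distance, let $(E_n)_{n=1}^\infty$ list each member of this subfamily infinitely often, and put $E_{\mathcal C,p}:=\lsum{p}_nE_n$.
\end{definition}

The space $E=E_{\mathcal C,p}$ is separable, reflexive, and isometric to $\ell^p(E)$. Every countable $\ell^p$-sum of members of $\mathcal C$ factors through it with constant $1+\epsilon$, for any $\epsilon>0$. There are two main examples:
\begin{itemize}
\item The class of all finite-dimensional spaces is $p$-suitable for every $p$. It yields the space $C_p$ of \cite{WBJ}.
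\item For $p\neq2$, the class of spaces that embed isometrically into some $\ell^p_N$ is $p$-suitable, with $q=p$. It yields a closed subspace of $\ell^p$.
\end{itemize}

An operator from $\lsum{p}_nY_n$ to $\lsum{p}_nZ_n$ is \emph{tridiagonal} if it maps each $Y_n$ into $Z_{n-1}\oplus Z_n\oplus Z_{n+1}$; summands with index $n\le0$ are understood to be zero. The next lemma is the blocking technique of W.~B.~Johnson and M.~Zippin (\cite{JZ}).

\begin{lemma}\label{block}
Let $p\in(1,\infty)$, let $E$ be an $\ell^p$-sum of a sequence of finite-dimensional spaces, let $T_1,\dots,T_m\in\B(E)$ be contractions, and let $\eta>0$. Then the summands can be grouped into consecutive finite blocks $F_k$ so that there are tridiagonal contractions $T_j'$ on $E=\lsum{p}_kF_k$ with $\|T_j-T_j'\|\le2\eta$.
\end{lemma}
\begin{proof}
Let $P_n$ be the projection onto the first $n$ summands. Both $(P_n)$ and $(P_n^*)$ converge strongly to the identity. We can therefore choose $0=n_0<n_1<\cdots$ inductively such that, with $Q_k:=P_{n_k}-P_{n_{k-1}}$, the operators
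\[
D_{j,k}:=(1-P_{n_{k+1}})T_jQ_k+Q_kT_j(1-P_{n_{k+1}})
\]
have norm at most $2^{-k}\eta$. If $|k-l|\ge2$, then $Q_l(\sum_iD_{j,i})Q_k=Q_lT_jQ_k$. Put $F_k:=Q_kE$ and $T_j':=(1+\eta)^{-1}(T_j-\sum_iD_{j,i})$.
\end{proof}

\begin{lemma}\label{cut}
Let $\mathcal C$ be $p$-suitable, let $Z_n\in\mathcal C$ for $n\in\N$, and let $\Theta\colon\lsum{p}_nY_n\to Z:=\lsum{p}_nZ_n$ be a bounded tridiagonal operator that is bounded below. Let $G$ be its domain with the norm $\|\Theta\,\cdot\,\|$. Then $G$ factors through $E_{\mathcal C,p}$ with constant $1+\epsilon$ for every $\epsilon>0$.
\end{lemma}
\begin{proof}
Write $\Theta=\Theta_{-1}+\Theta_0+\Theta_1$, where $\Theta_k$ maps $Y_n$ into $Z_{n+k}$. These diagonals are bounded; put $K:=\|\Theta_{-1}\|_{\B(G,Z)}+\|\Theta_1\|_{\B(G,Z)}$.

Bounded functions on $\Z$ act on $G$ and $Z$ by coordinatewise multiplication. If $(f_t)_{t\in\Z}$ are functions with $|f_t|\le1$, at most $D$ of which are non-zero at any given point, then
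\begin{equation}\label{overlap}
\Big(\sum_t\|f_tz\|^p\Big)^{1/p}\le D^{1/p}\|z\|\quad\text{and}\quad\Big\|\sum_tf_tz_t\Big\|\le D^{1/p'}\Big(\sum_t\|z_t\|^p\Big)^{1/p}
\end{equation}
for $z,z_t\in Z$. The second estimate is H\"older's inequality in each coordinate.

Fix $L\in\N$, and let $h_t$ be the indicator function of $\{t,\dots,t+L-1\}$. Then
\begin{equation}\label{comm}
\Theta h_t=h_t\Theta+e_{t,-1}\Theta_{-1}+e_{t,1}\Theta_1,\qquad\text{where }e_{t,k}(n):=h_t(n-k)-h_t(n).
\end{equation}
The estimates (\ref{overlap}) apply to $(h_t)_t$ with $D=L$, and to $(e_{t,-1})_t$ and $(e_{t,1})_t$ with $D=2$.

The subspace $G_t:=h_tG$ of $G$ is mapped isometrically by $\Theta$ into $Z_{t-1}\oplus_p\cdots\oplus_pZ_{t+L}$, so it belongs to $\mathcal C$. On finitely supported vectors, define
\begin{align*}
U&\colon G\to\lsum{p}_tG_t,&y&\mapsto L^{-1/p}(h_ty)_t,\\
R&\colon\lsum{p}_tG_t\to G,&(y_t)_t&\mapsto L^{-1/p'}\sum_th_ty_t.
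\end{align*}
By (\ref{overlap}) and (\ref{comm}), they extend to operators with
\[
\|U\|\le1+(2/L)^{1/p}K\qquad\text{and}\qquad\|R\|\le1+(2/L)^{1/p'}K.
\]
Since $\sum_th_t^2=L$, we have $RU=\id_G$. Both bounds tend to $1$ as $L\to\infty$, and $\lsum{p}_tG_t$ factors through $E_{\mathcal C,p}$ with constants arbitrarily close to $1$.
\end{proof}

We are ready for the main result.

\begin{theorem}\label{main}
Let $p\in(1,\infty)$, let $\mathcal C$ be $p$-suitable, and let $E=E_{\mathcal C,p}$. Then $\B(E)\cong\B(\ell^p(E))$ is $1$-amenable.
\end{theorem}
\begin{proof}
Let $T_1,\dots,T_m\in\B(E)$ be contractions, and let $\epsilon\in(0,1)$. Lemma \ref{block} gives a decomposition $E=\lsum{p}_nF_n$ with $F_n\in\mathcal C$ and tridiagonal contractions $T_j'$ with $\|T_j-T_j'\|\le\epsilon/8$. Apply Proposition \ref{tensor} to $T_1',\dots,T_m'$, with $\epsilon/2$ in place of $\epsilon$ and with $q$ as in Definition \ref{univ}. Give $\ell^q_s\otimes E$ the norm of
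\[
Z:=\lsum{p}_n\ell^q_s(F_n).
\]
This norm is admissible, and the summands $\ell^q_s(F_n)$ belong to $\mathcal C$. Let $G$ and $\dd$ be the resulting space and tensor.

The entries of $\Theta$ are linear combinations of $\id_E,T_1',\dots,T_m'$. Hence $\Theta$ is tridiagonal as an operator from $E^{2r}=\lsum{p}_n\ell^p_{2r}(F_n)$ to $Z$. By Lemma \ref{cut}, $G$ factors through $E$ with constant $1+\epsilon$. Finally, $\Delta\dd=\id_E$, $\|\dd\|\le1+\epsilon/2\le2$, and
\[
\|T_j\cdot\dd-\dd\cdot T_j\|\le\frac\epsilon2+2\|T_j-T_j'\|\|\dd\|\le\epsilon\qquad(j=1,\dots,m).
\]
Thus Lemma \ref{crit} applies.
\end{proof}

\begin{corollary}
The algebra $\B(C_p)$ is amenable for every $p\in(1,\infty)$. If also $p\neq2$, then $\ell^p$ has an infinite-dimensional closed subspace $E$ with $\B(E)$ amenable. For each of these spaces $E$, the algebra $\ell^\infty(\K(E))$ is amenable as well.
\end{corollary}
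\begin{proof}
Only the last claim needs proof. By \cite[Theorem 2.1]{DR}, the amenability of $\B(\ell^p(E))$ implies that of $\ell^\infty(\B(\ell^p(E)))\cong\ell^\infty(\B(E))$. The projections $P_n$ from the proof of Lemma \ref{block} form a bounded approximate identity for $\K(E)$. So $\ell^\infty(\K(E))$ is a closed ideal with a bounded approximate identity in an amenable algebra, and such ideals are amenable (\cite[Proposition 2.3.3]{LoA}).
\end{proof}

Theorem \ref{main} and Corollary \ref{endcor} together determine the range of $p$:

\begin{corollary}\label{range}
Let $p\in[1,\infty]$. There is a reflexive Banach space $E\neq\{0\}$ with $\B(\ell^p(E))$ amenable if and only if $1<p<\infty$.
\end{corollary}

\begin{remark}
Theorem \ref{main} contradicts \cite[Corollary 3.4]{DN}. That statement is deduced from \cite[Theorem 2.5 and Corollary 2.6]{DN}, which assert the following: if $\A$ is Arens regular and $\A^{**}$ is amenable, then so is every closed subalgebra $\mathfrak B$ of $\A^{**}$ that contains $\A$ as an ideal. This fails for $\A=c_0$. Let $(z_n)$ be dense in the unit circle, and let
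\[
\mathfrak B:=c_0+\{(f(z_n))_n:f\text{ in the disc algebra}\}\subset\ell^\infty.
\]
Since $\limsup_n|f(z_n)|=\|f\|_\infty$, the algebra $\mathfrak B$ is closed, and $\mathfrak B/c_0$ is the disc algebra, which is not amenable. (The virtual diagonal proposed in \cite{DN} lies in $(\A\Tensor\A)^{**}$. Its image under $\Delta^{**}$ thus lies in $\A^{\perp\perp}\subset\mathfrak B^{**}$ and cannot act as an identity on elements of $\mathfrak B\setminus\A$.)
\end{remark}

If we give up separability, Proposition \ref{tensor} shows that no complemented subspace can by itself prevent $\B(E)$ from being amenable.

\begin{theorem}
Every Banach space $X$ is isometric to a $1$-complemented subspace of a Banach space $E$ such that $\B(E)$ is $1$-amenable. If $X$ is reflexive, then $E$ can be chosen reflexive.
\end{theorem}
\begin{proof}
Let $\kappa$ be an infinite cardinal not less than the density character of $X$. Let $\mathcal X$ be a set of representatives for the isometry classes of Banach spaces of density character at most $\kappa$; if $X$ is reflexive, use only the reflexive ones. Let $(E_i)_{i\in I}$ list each member of $\mathcal X$ exactly $|\mathcal X|$ times, so that $|I|=|\mathcal X|$. Put $E:=\lsum{2}_{i\in I}E_i$, with coordinate projections $Q_i$. Every $\ell^2$-sum of at most $|I|$ members of $\mathcal X$ is isometric to a $1$-complemented subspace of $E$.

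Let $T_1,\dots,T_m\in\B(E)$ be contractions. Join $i,i'\in I$ by an edge if $Q_{i'}T_jQ_i\neq0$ or $Q_iT_jQ_{i'}\neq0$ for some $j$. Vectors in $E$ and in $E^*$ have countable support. Moreover, $E_i$ has a dense subset and a separating set of functionals, both of cardinality at most $\kappa$. Hence each vertex has at most $\kappa$ neighbours, and each connected component has at most $\kappa$ elements. Grouping the summands by components gives $E=\lsum{2}_\gamma F_\gamma$, where each $F_\gamma$ is isometric to a member of $\mathcal X$ and invariant under all $T_j$.

Apply Proposition \ref{tensor} with $q=4$ and the admissible norm of $\lsum{2}_\gamma\ell^4_s(F_\gamma)$. Then $\Theta$ is block diagonal, so $G$ is isometric to the $\ell^2$-sum of the closed subspaces $\Theta(F_\gamma^{2r})\subset\ell^4_s(F_\gamma)$. Each of these is isometric to a member of $\mathcal X$. Thus $G$ factors through $E$ with constant $1$, and Lemma \ref{crit} applies.
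\end{proof}

A Banach algebra is represented isometrically on its unitization $X$, and $\B(X)$ is a corner of $\B(E)$ for $E$ as above. Hence:

\begin{corollary}
Every Banach algebra is isometrically isomorphic to a closed subalgebra of a $1$-amenable Banach algebra.
\end{corollary}

\begin{remark}
By Corollary \ref{lustcor}, none of the spaces $E_{\mathcal C,p}$ has l.u.st. We do not know whether $\B(E)$ can be amenable for an infinite-dimensional $E$ with an unconditional basis, nor whether Corollary \ref{endcor} holds for every $E\neq\{0\}$.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{Ald} E.~Aldabbas, \emph{Amenability properties of certain Banach algebras of operators on Banach spaces}. PhD thesis, University of Alberta, 2017.
\bibitem{AH} S.~A.~Argyros and R.~G.~Haydon, A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem. \emph{Acta Math.} 206 (2011), 1--54.
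\bibitem{BGS} M.~Bre\v sar, M.~Gra\v si\v c, and J.~S\'anchez Ortega, Zero product determined matrix algebras. \emph{Linear Algebra Appl.} 430 (2009), 1486--1498.
\bibitem{Cho} Y.~Choi, A short proof that $\B(L_1)$ is not amenable. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 151 (2021), 1758--1767.
\bibitem{Dav} A.~M.~Davie, The approximation problem for Banach spaces. \emph{Bull. London Math. Soc.} 5 (1973), 261--266.
\bibitem{DN} M.~Daws and M.~Neufang, (Non-)amenability of $\B(E)$ and Banach space geometry. Preprint, January 2023, arXiv:2301.03562.
\bibitem{DR} M.~Daws and V.~Runde, Can $\B(\ell^p)$ ever be amenable? \emph{Studia Math.} 188 (2008), 151--174.
\bibitem{DJT} J.~Diestel, H.~Jarchow, and A.~Tonge, \emph{Absolutely Summing Operators}. Cambridge University Press, 1995.
\bibitem{Dit} S.~Z.~Ditor, Averaging operators in $C(S)$ and lower semicontinuous sections of continuous maps. \emph{Trans. Amer. Math. Soc.} 175 (1973), 195--208.
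\bibitem{Enf} P.~Enflo, A counterexample to the approximation problem in Banach spaces. \emph{Acta Math.} 130 (1973), 309--317.
\bibitem{GL} Y.~Gordon and D.~R.~Lewis, Absolutely summing operators and local unconditional structures. \emph{Acta Math.} 133 (1974), 27--48.
\bibitem{Joh1} B.~E.~Johnson, Cohomology in Banach algebras. \emph{Mem. Amer. Math. Soc.} 127 (1972).
\bibitem{Joh2} B.~E.~Johnson, Approximate diagonals and cohomology of certain annihilator Banach algebras. \emph{Amer. J. Math.} 94 (1972), 685--698.
\bibitem{WBJ} W.~B.~Johnson, Factoring compact operators. \emph{Israel J. Math.} 9 (1971), 337--345.
\bibitem{JL} W.~B.~Johnson and J.~Lindenstrauss, Examples of $\mathcal L_1$ spaces. \emph{Ark. Mat.} 18 (1980), 101--106.
\bibitem{JT} W.~B.~Johnson and L.~Tzafriri, On the local structure of subspaces of Banach lattices. \emph{Israel J. Math.} 20 (1975), 292--299.
\bibitem{JZ} W.~B.~Johnson and M.~Zippin, On subspaces of quotients of $(\sum G_n)_{\ell_p}$ and $(\sum G_n)_{c_0}$. \emph{Israel J. Math.} 13 (1972), 311--316.
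\bibitem{MPZ} P.~Motakis, D.~Puglisi, and D.~Zisimopoulou, A hierarchy of Banach spaces with $C(K)$ Calkin algebras. \emph{Indiana Univ. Math. J.} 65 (2016), 39--67.
\bibitem{Oza} N.~Ozawa, A note on non-amenability of $\B(\ell_p)$ for $p=1,2$. \emph{Internat. J. Math.} 15 (2004), 557--565.
\bibitem{Pis} G.~Pisier, On Read's proof that $B(\ell_1)$ is not amenable. In: \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1850, Springer, 2004, 269--275.
\bibitem{Rea} C.~J.~Read, Relative amenability and the non-amenability of $B(l^1)$. \emph{J. Aust. Math. Soc.} 80 (2006), 317--333.
\bibitem{LoA} V.~Runde, \emph{Lectures on Amenability}. Lecture Notes in Math. 1774, Springer, 2002.
\bibitem{Run} V.~Runde, $\B(\ell^p)$ is never amenable. \emph{J. Amer. Math. Soc.} 23 (2010), 1175--1185.
\bibitem{Sur} V.~Runde, (Non-)amenability of $\B(E)$. \emph{Banach Center Publ.} 91 (2010); arXiv:0909.2628.
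\bibitem{Sza} A.~Szankowski, Subspaces without the approximation property. \emph{Israel J. Math.} 30 (1978), 123--129.
\bibitem{Tza} L.~Tzafriri, On Banach spaces with unconditional bases. \emph{Israel J. Math.} 17 (1974), 84--93.
\end{thebibliography}
\end{document}
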